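\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\vep}{\varepsilon}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\zc}{\zeta^\circ}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\supp}{\operatorname{supp}}

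\begin{document}
\title{Kinetic Limit and Self-Averaging for General\\
Harmonic Crystals with Random Masses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a harmonic crystal in dimension $d\ge2$ whose masses fluctuate at
order $\sqrt\vep$. Lukkarinen and Spohn derived a linear Boltzmann equation for
the averaged Wigner function of one pinned band in $d=3$, under a dispersive
and a crossing hypothesis. We prove that the Wigner function itself follows the
Boltzmann equation, in probability, with a polynomial error and up to times
$\vep^{-1-\kappa}$. For exponentially decaying couplings we only need that no
band is one-dimensional, and only finitely many frequencies are left out. The
crystal may be unpinned, and its bands may cross or be degenerate. For scalar
displacements our condition on the couplings is also necessary.
\end{abstract}

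\tableofcontents

\section{Introduction}

A lattice wave in a crystal with isotope disorder is scattered a little by
every atom. If the masses are $(1+\sqrt\vep\,\xi_y)^{-2}$, these effects add up
to order one after a time $\vep^{-1}$. Kinetic theory predicts that on this
scale the Wigner function obeys a linear Boltzmann equation. For a single band
with dispersion relation $\omega$ it reads
\begin{equation}\label{eq:B}
\partial_tW+\frac{\nabla\omega}{2\pi}\cdot\nabla_xW
=2\pi\E[\xi_0^2]\,\omega(k)^2\!\int\! dk'\,\delta(\omega(k)-\omega(k'))
\bigl(W(k')-W(k)\bigr).
\end{equation}
For several bands the rates are those of Tamura \cite{Tam}. Formal derivations
of such equations can be found in \cite{RPK,BFPR}.

Lukkarinen and Spohn \cite{LS} proved \eqref{eq:B} for the disorder average of
$W$, by adapting the graph expansion of Erd\H os and Yau \cite{EY}. Their theorem
concerns one band in $d=3$ with $\min\omega>0$. It assumes a $t^{-3/2}$
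dispersive bound and an estimate on crossed recollisions. They point out that
physical crystals are not pinned, and that self-averaging should hold.
Lukkarinen \cite{Luk} later verified the crossing estimate for a large class of
analytic $\omega$ in $d\ge3$, which includes Morse functions. Butz \cite{BuT}
obtained the kinetic limit, with self-averaging, for the scalar wave equation
in the continuum.

More is known for the random Schr\"odinger equation. Self-averaging on $\Z^3$ is
due to Chen \cite{Ch} and Butz \cite{Bu}. Diffusion slightly beyond the kinetic
time was proved by Erd\H os, Salmhofer and Yau \cite{ESY}, and in $d\ge2$ by
Hern\'andez \cite{He} and by Black, Drogin and Hern\'andez \cite{BDH}. For the
nearest neighbour Anderson model in $d\ge3$, the recent preprints \cite{OAI,YY}
and the works discussed in \cite{YY} reach much longer scales. All of these
results concern a single band with an explicit dispersion relation.

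We ask which crystals obey the Boltzmann equation. Our answer is that, apart
from finitely many frequencies, every crystal with exponentially decaying
couplings does, provided that none of its bands is one-dimensional. No pinning,
Morse, dispersive or crossing hypothesis remains. The convergence holds in
probability, has a polynomial rate, and persists up to times $\vep^{-1-\kappa}$.
For scalar displacements we deduce a heat equation for the energy. In that case
we also decide the question at each noncritical frequency: the self-averaging
limit holds if and only if the energy shell contains no piece of a hyperplane.

The proof uses no graphs. We split a random wave according to the set of masses
on which it depends. Recollisions then form a single operator, whose norm grows
only linearly in the number of collisions (Lemma~\ref{lem:X}). A trace
inequality gives an a priori bound on the true resolvent
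(Lemma~\ref{lem:apriori}). Self-averaging follows because creation and
annihilation of a collision are almost adjoint for a typical realization of the
masses (Lemma~\ref{lem:adj}).

Several ingredients have earlier sources. The non-repeating series with a
renormalized propagator is the main term of \cite{ESY}. The $\ell^4$ norm of the
resolvent is used as a measure of crossings in \cite{BDH}. The Fock space
picture of a random potential, with estimates on the particle number, is
developed by Breteaux and Nier \cite{BN}. Approximating a resolvent one chaos at
a time is familiar from weakly coupled stochastic equations \cite{CGT}. The
extrapolation of the noise semigroup in Appendix~\ref{app:sq} is a device used
by Eskenazis and Ivanisvili \cite{EI}.

\section{Main result}

\subsection{Discrete wave equation}

Let $d\ge2$ and $\nu\ge1$. The displacements $q_y\in\R^\nu$, $y\in\Z^d$, satisfy
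\begin{equation}\label{eq:newton}
m_y\ddot q_y=-\sum_{y'}\alpha(y-y')q_{y'},\qquad m_y=(1+\sqrt\vep\,\xi_y)^{-2}.
\end{equation}
The $\xi_y$ are i.i.d., bounded, real symmetric $\nu\times\nu$ matrices with mean
zero. Thus several atoms per cell are allowed. The matrices $\alpha(y)$ are
real, and $\hat\alpha(k)=\sum_ye^{-2\pi ik\cdot y}\alpha(y)$ is smooth and
positive semidefinite on $\T^d=\R^d/\Z^d$. Its square root $\Omega(k)$ is then
Lipschitz \cite[Theorem 5.2.3]{SV}. The crystal is \emph{pinned} if
$\Omega(k)>0$ for all $k$. We identify Fourier multipliers with their symbols.

Put $\psi_\pm=\frac12(\Omega q\pm i\dot q)$ and
$\psi=(\psi_+,\psi_-)\in\cH=\ell^2(\Z^d;\C^{2\nu})$. Then \eqref{eq:newton} gives
\begin{equation}\label{eq:evol}
i(1+\zeta)\dot\psi=H_0\psi,\quad H_0=\Omega\oplus(-\Omega),\quad
\zeta_y=P\otimes(m_y-1),\quad
P=\tfrac12\begin{pmatrix}1&-1\\-1&1\end{pmatrix}.
\end{equation}
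We allow any deterministic $\psi(0)\in\cH$, and call it \emph{real} if
$\psi_-(0)=\overline{\psi_+(0)}$. The operator $H=(1+\zeta)^{-1}H_0$ is
self-adjoint for the scalar product $\ip{\cdot,(1+\zeta)\cdot}$. The wave
function of \cite{LS} is $(1+\zeta)^{1/2}\psi=\psi+O(\sqrt\vep)$, so the two
conventions give the same limits.

\subsection{Wigner function and dispersion relation}

For $p\in\R^d$ write $k^\pm=k\pm\vep p/2$. For a bounded matrix function $f$ set
\begin{equation}
F^\vep_t(p,f)=\int_{\T^d}dk\;\hat\psi_+(t/\vep,k^-)\cdot f(k)\,
\hat\psi_+(t/\vep,k^+),
\end{equation}
where the dot is the Hermitian scalar product. This random variable is the
Wigner function $W^\vep_{++}$ of \cite{LS} at the kinetic time $t$, tested
against $e^{-2\pi ip\cdot x}f(k)$.

Let $r$ be the largest number of distinct eigenvalues of any $\Omega(k)$, and let
\[
\Delta(k)=\det\bigl(\tr\hat\alpha(k)^{a+b}\bigr)_{a,b=0}^{r-1},\qquad
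\cO=\{k:\Delta(k)>0\}.
\]
By the Vandermonde formula, $\cO$ is the set where there are $r$ distinct
eigenvalues $\omega_1<\dots<\omega_r$, and their gaps are at least $c\Delta$. Let
$\Pi_j(k)$ be the eigenprojections. We assume that $\cO$ has full measure. This
is automatic if $\alpha$ decays exponentially. If $\nu=1$, then $\Delta=1$.

\begin{definition}\label{def:reg}
Fix $0<\gamma<1$. A frequency $\lambda_0>0$ is \emph{regular} if it lies in an
open interval $I\subset(0,\infty)$ with the following properties. There are
positive measures $\rho_{j,\lambda}$ on $\cO$, carried by the shells
$\{\omega_j=\lambda\}$, with
$\mathbf 1(\omega_j\in I)\,dk=\int_Id\lambda\,\rho_{j,\lambda}(dk)$. For some $C$
and all $\lambda,\lambda'\in I$, $0<\beta\le1$,
\begin{itemize}
\item[\rm(R1)] $\int\Delta^{-\gamma}d\rho_{j,\lambda}\le C$,
\item[\rm(R2)] $|\int f\,d\rho_{j,\lambda}-\int f\,d\rho_{j,\lambda'}|
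\le C|\lambda-\lambda'|^\gamma\|f\|_{C^1(\T^d)}$,
\item[\rm(R3)] $\sum_x|(\Omega-\lambda-i\beta)^{-1}(x,0)|^4\le C\beta^{\gamma-1}$.
\end{itemize}
The open set of regular frequencies is denoted by $\cR$.
\end{definition}

Under the hypotheses of \cite{LS} one has $\cR=(0,\infty)$, see
Section~\ref{sec:crit}. The next theorem shows that regularity needs almost no
hypothesis. Call a band \emph{one-dimensional} if, on some open subset of $\cO$,
it is a nonconstant function of a single linear form $e\cdot k$. Call a shell
\emph{flat} if it contains a relatively open piece of a hyperplane.

\begin{theorem}\label{th:disp}
Let $\alpha$ decay exponentially.
\begin{itemize}
\item[\rm(a)] If no band is one-dimensional, then for some $\gamma$ all but
finitely many $\lambda>0$ are regular.
\item[\rm(b)] Let $\nu=1$, and let $\lambda_0>0$ not be a critical value of
$\omega$. If $\{\omega=\lambda_0\}$ is not flat, then $\lambda_0$ is regular for
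some $\gamma$.
\item[\rm(c)] In the setting of {\rm(b)}, let the shell be flat and
$\E\xi_0^2>0$. Then there are a smooth $f$ and real initial data satisfying
\eqref{eq:IC} below, with $\mu_0$ carried by this shell, such that
$F^\vep_t(0,f)-\E F^\vep_t(0,f)$ does not tend to zero in probability for a set of
$t$ of positive measure.
\end{itemize}
\end{theorem}

For $\nu=1$ and nonconstant $\omega$, the band is one-dimensional exactly when
$\alpha$ is supported on a line. The crystal is then a bundle of independent
chains, and every nonempty shell is flat. So in the scalar case the condition in
(a) cannot be weakened.

\subsection{Main Theorem}

For $\lambda\in\cR$ define the self-energy
\begin{equation}\label{eq:Theta}
\Theta(\lambda)=\tfrac32\lambda\,\E[\xi_0^2]
+2\lambda^3\,\E[\xi_0\,g(\lambda)\,\xi_0],\qquad
g(\lambda)=\int dk\,\bigl(\hat\alpha(k)-(\lambda+i0)^2\bigr)^{-1}.
\end{equation}
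The Boltzmann equation acts on observables $f=\sum_jf_j$ with $f_j=\Pi_jf_j\Pi_j$.
With $\lambda=\omega_j(k)$ and $\Theta_j=\Pi_j\Theta(\lambda)\Pi_j$, its generator
is
\begin{equation}\label{eq:L}
(L_pf)_j=-ip\cdot\nabla\omega_j\,f_j+i(f_j\Theta_j-\Theta_j^*f_j)
+2\pi\lambda^2\,\Pi_j\,\E\Bigl[\xi_0\sum_l\int\! f_l\,d\rho_{l,\lambda}\;\xi_0
\Bigr]\Pi_j .
\end{equation}
It preserves the frequency $\lambda$, and $e^{tL_p}$ is a contraction in the
supremum norm (Appendix~\ref{app:coll}). For $\nu=1$ it is the dual of
\eqref{eq:B}, Fourier transformed in $x$. For simple bands with unit
eigenvectors $e_j(k)$, it describes jumps $(k,j)\to(k',l)$ at the rate
$2\pi\lambda^2\,\E|e_l(k')\cdot\xi_0e_j(k)|^2\rho_{l,\lambda}(dk')$.

\begin{theorem}\label{th:main}
There is $\kappa>0$, depending only on $\gamma$, with the following property. Let
$\chi\in C_c^\infty(\cR)$, $b\in C^1(\T^d;\C^{\nu\times\nu})$, $\delta_0>0$, and
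$f=\sum_j\chi(\omega_j)\Pi_jb\,\Pi_j$. Then for all small $\vep$
\begin{equation}\label{eq:main}
\E\bigl|F^\vep_t(p,f)-F^\vep_0(p,e^{tL_p}f)\bigr|\le C\vep^\kappa
\qquad\text{for}\quad 0\le t\le\vep^{-\kappa},\ |p|\le\vep^{-\kappa},
\end{equation}
uniformly over all $\psi(0)$ with $\|\psi(0)\|\le1$ and $\hat\psi_+(0,k)=0$
whenever $\Delta(k)<\delta_0$.
\end{theorem}

For $\nu=1$ the support condition is empty if $\delta_0\le1$. To state the
kinetic limit, consider initial data $\psi^\vep$ such that, for some bounded
positive matrix-valued measure $\mu_0$ and all $p$ and all continuous $b$,
\begin{equation}\label{eq:IC}
\sup_\vep\|\psi^\vep\|<\infty,\qquad
\lim_{\vep\to0}F^\vep_0(p,b)=\int e^{-2\pi ip\cdot x}\tr\bigl(b(k)\mu_0(dx\,dk)\bigr).
\end{equation}
This follows from the assumptions (IC1)--(IC3) of \cite{LS}, by Appendix~B of
that paper.

\begin{corollary}\label{cor:kin}
Assume \eqref{eq:IC}. Let $\mu_0$ be carried by $\{k\in\cO\}$, and each
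$\tr(\Pi_j\mu_0)$ by $\{\omega_j\in\cR\}$. Let the data be real or the crystal be
pinned. Then for all $t\ge0$, $p\in\R^d$, and $f=\sum_j\Pi_jb\,\Pi_j$ with $b$
continuous,
\[
F^\vep_t(p,f)\longrightarrow
\int e^{-2\pi ip\cdot x}\tr\bigl((e^{tL_p}f)(k)\,\mu_0(dx\,dk)\bigr)
\quad\text{in }L^1(\PP).
\]
\end{corollary}

Integration over $p$ gives the same statement for Schwartz test functions. Hence
Corollary~\ref{cor:kin} contains the main theorem of \cite{LS} and adds
self-averaging to it.

Some limitations should be stated. The frequency zero is excluded, as it must
be: for data concentrating at an acoustic point, $\mu_0$ does not determine the
energy transport even without disorder \cite{HLTT}. Theorem~\ref{th:disp}(c)
disproves self-averaging and makes no claim about the mean. Our $\kappa$ is
small, and we do not reach the very long times now accessible for the Anderson
model.

Section~\ref{sec:proof} reduces Theorem~\ref{th:main} to two propositions.
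Section~\ref{sec:chaos} contains the estimates on the random resolvent, and
Section~\ref{sec:mainterm} uses them to prove the propositions.
Theorem~\ref{th:disp} is proved in Section~\ref{sec:disp}. In
Section~\ref{sec:energy} we prove Corollary~\ref{cor:kin} and derive the heat
equation.

\section{Proof of the Main Theorem}\label{sec:proof}

Put $T=\vep^{-\kappa}$ and $\beta=\vep/T$. For small $\vep$ we write
\[
X\preceq Y\ \text{ if }\ X\le T^CY,\qquad X\ll Y\ \text{ if }\ X\le\vep^cT^CY,
\]
with exponents $c,C>0$ that depend only on $\gamma$. Constants and powers of
$|\ln\vep|$ are $\preceq1$. At the end, $\kappa$ is chosen so small that each of
the finitely many factors $\vep^cT^C$ is at most $1/T^2$.

A $\nu\times\nu$ matrix is regarded as the $++$ block of a $2\nu\times2\nu$
matrix. Define operators on $\cH$ by
\[
\ip{u,A_fu'}=\int dk\,\hat u(k^-)\cdot f(k)\hat u'(k^+),\qquad
R(z)=(H_0-z)^{-1},\qquad G(z)=(H_0-z(1+\zeta))^{-1}.
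\]
We have $\|A_f\|\le\|f\|_\infty$ and $\|G(z)\|\le2/|\im z|$. Duhamel's formula
gives $\|e^{i\tau H}-e^{i\tau H_0}\|\le C\sqrt\vep\,|\tau|$. By Fourier inversion,
\begin{equation}\label{eq:fc}
\|\chi_0(H)-\chi_0(H_0)\|\le C\sqrt\vep\qquad\text{for every }
\chi_0\in C_c^\infty(\R).
\end{equation}
Thus $\chi_0(H_0)$ commutes with the dynamics up to $O(\sqrt\vep)$, uniformly in
time.

Choose $\chi_0,\chi_1\in C_c^\infty(\cR;[0,1])$ with $\chi_0=1$ near $\supp\chi$
and $\chi_1=1$ near $\supp\chi_0$. Then
$A_f=\chi_0(H_0)A_f\chi_0(H_0)+O(\vep|p|)$, and the same holds for $e^{tL_p}f$.
At a cost $O(\sqrt\vep+\vep|p|)$ in \eqref{eq:main} we may therefore work with
\begin{equation}\label{eq:red}
\varphi=\chi_0(H_0)\psi(0),\qquad
\psi_t=e^{-itH/\vep}(1+\zeta)^{-1}\varphi,\qquad F_t=\ip{\psi_t,A_f\psi_t},
\end{equation}
and with $\ip{\varphi,A_{e^{tL_p}f}\varphi}$ in place of
$F^\vep_0(p,e^{tL_p}f)$. Note that
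\begin{equation}\label{eq:lap}
\int_0^\infty d\tau\,e^{iz\tau}\psi_{\vep\tau}=-iG(z)\varphi,\qquad\im z>0 .
\end{equation}

\begin{proposition}\label{pr:lap}
Let $s=2/T-i\theta$ with real $\theta$, $|\theta|\preceq1$, and let
$\tilde f=(s-L_p)^{-1}f$. Then
$\E\bigl|\int_0^\infty e^{-st}F_t\,dt-\ip{\varphi,A_{\tilde f}\varphi}\bigr|\ll1$.
\end{proposition}

\begin{proposition}\label{pr:equi}
For $0\le t\le T$ and $0\le h\le1$ we have $\E|F_{t+h}-F_t|\preceq\sqrt h+\vep^c$.
\end{proposition}

To deduce the theorem, let $Z_t=F_t-\ip{\varphi,A_{e^{tL_p}f}\varphi}$. It is
bounded. It also obeys the estimate of Proposition~\ref{pr:equi}, because
$\|L_p\|\preceq1$. Fix $t\le T$. Let $w$ be a smooth probability density on
$(t,t+h)$, obtained by scaling a fixed one, with $h=T^{-C_1}$. If $C_1$ is large,
then $\E|Z_t-\int wZ|\le C/T$.

The Fourier transform of $w(t')e^{2t'/T}$ is bounded by $C(1+h|\theta|)^{-2}$, so
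\[
\E\Bigl|\int wZ\Bigr|\le C\int\frac{d\theta}{(1+h|\theta|)^2}\,
\E\Bigl|\int_0^\infty e^{-st'}Z_{t'}\,dt'\Bigr| .
\]
The range $|\theta|\le T^{2C_1+2}$ contributes $\ll1$ by
Proposition~\ref{pr:lap}. On the rest the inner integral is at most $CT$, which
contributes $C/T$. Hence $\E|Z_t|\le C/T$. This proves Theorem~\ref{th:main}.
\qed

\section{Chaos expansion of the resolvent}\label{sec:chaos}

In this section $\lambda\in\supp\chi_1$ and $z=\lambda+\vep\theta+i\beta$ with
$|\theta|\preceq1$.

\subsection{The renormalized propagator}

Write $\zeta_y=\bar\zeta+\zc_y$ with $\bar\zeta=\E\zeta_0$. For a $2\nu\times2\nu$
matrix $Y$ let $\cS[Y]=4\E[(P\otimes\xi_0)Y(P\otimes\xi_0)]$. Expanding $m_y$ gives
\begin{equation}\label{eq:mom}
\bar\zeta=3\vep P\otimes\E[\xi_0^2]+O(\vep^{3/2}),\qquad
\E[\zc_0Y\zc_0]=\vep\cS[Y]+O(\vep^{3/2}|Y|).
\end{equation}
Let $R_0=\int R(k;\lambda+i0)\,dk$. Since $PR_0P=P\otimes\lambda g(\lambda)$,
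\begin{equation}\label{eq:Sigma}
\Sigma:=3\lambda P\otimes\E[\xi_0^2]+\lambda^2\cS[R_0]=2P\otimes\Theta(\lambda).
\end{equation}
The $++$ block of $\Sigma$ is $\Theta(\lambda)$, and $\im\Sigma\ge0$. We put
\[
M=(H_0-z-\vep\Sigma)^{-1},\qquad
D(k)=1+\vep^{-1}\operatorname{dist}(\lambda,\operatorname{spec}H_0(k)).
\]
By (R1), the set where $\operatorname{dist}(\lambda,\operatorname{spec}H_0(k))
\le\ell$ has measure at most $C\ell$, for every $\ell>0$. Hence
\begin{equation}\label{eq:D}
\int D^{-a}\,dk\le C_a\vep\quad(a>1),\qquad\int D^{-1}dk\preceq\vep .
\end{equation}

\begin{lemma}\label{lem:free}
The following hold.
\begin{itemize}
\item[\rm(a)] $\im M=\vep M^*(T^{-1}+\im\Sigma)M$ and
$|M(k)|+|R(k)|\preceq(\vep D(k))^{-1}$.
\item[\rm(b)] $\|M^*\|_{\ell^2\to\ell^4}\ll\vep^{-3/4}$ and
$\|M(x,\cdot)\|_4\ll\vep^{-1/4}$.
\item[\rm(c)] $\|u\|_4\le C\vep^{1/4}\|D^{1/3}u\|$ for $u\in\cH$.
\item[\rm(d)] $|M(x,x)-R_0|\ll1$.
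\end{itemize}
\end{lemma}

\begin{proof}
The identity in (a) follows from the definition, and it implies
$\|M\|\le1/\beta$. The bound for $R$ is clear. That for $M$ follows from
$M=R+\vep M\Sigma R$.

For (b) we use a $TT^*$ argument. By (R3) the kernel of $R^*R=\beta^{-1}\im R$
has $\ell^4$ norm $\ll\vep^{-5/4}$. Young's inequality gives
$\|R^*R\|_{\ell^{8/7}\to\ell^8}\ll\vep^{-5/4}$, and so
$\|R^*\|_{\ell^2\to\ell^8}\ll\vep^{-5/8}$. Interpolation with
$\|R^*\|\preceq\vep^{-1}$ yields $\|R^*\|_{\ell^2\to\ell^4}\ll\vep^{-3/4}$. Both
claims now follow from $M^*=R^*+\vep R^*\Sigma^*M^*$, (R3), and
$\|M(x,\cdot)\|_2\preceq\vep^{-1/2}$.

For (c), the Hausdorff--Young and H\"older inequalities give
$\|u\|_4\le C\|\hat u\|_{L^{4/3}}\le C\|D^{-1/3}\|_{L^4}\|D^{1/3}u\|$, and
\eqref{eq:D} applies. Part (d) is proved in Section~\ref{sec:shell}, using only
(a).
\end{proof}

\subsection{Recollisions}

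Let $\cK=L^2(\PP;\cH)$, with norm $\tn{\cdot}$. The symbols $\|\cdot\|$ and
$\ip{\cdot,\cdot}$ continue to refer to $\cH$, for fixed disorder. Let $\E_x$ be
the average over $\xi_x$ alone. Every $u\in\cK$ has an orthogonal Hoeffding
decomposition $u=\sum_Su_S$ over finite $S\subset\Z^d$. Here $u_S$ depends only on
$(\xi_x)_{x\in S}$, and $\E_xu_S=0$ for $x\in S$. Let $\cK_n$ be the span of the
components with $|S|=n$. Deterministic operators preserve each component. Define
\[
(Qu)(x)=u(x)-\E_xu(x),\qquad(au)(x)=\E_x[\zc_xu(x)],\qquad
(a^*u)(x)=\zc_x\E_xu(x),
\]
and $\Lambda=Q\zc Q$. Then $\zc=a+a^*+\Lambda$, $a=aQ$, and $a^*=Qa^*$. The three
operators have norm $O(\sqrt\vep)$ and change $n$ by $-1$, $+1$ and $0$.

On the component $S$, the projection $Q$ is multiplication by $\mathbf 1_S(x)$.
So for a Fourier multiplier $K$, acting on $\cK_n$,
\begin{equation}\label{eq:Q}
\|KQ\|+\|QK\|\le C\sqrt n\,\|K\|_{L^2(\T^d)},\qquad
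\|QKQ\|\le n\sup_x|K(x,0)| .
\end{equation}

For any deterministic operator $K$ on $\cH$ define $X_K$ by
\begin{equation}\label{eq:X}
(aKa^*u)(x)=\E[\zc_0K(x,x)\zc_0]\,u(x)+(X_Ku)(x).
\end{equation}
The first term is the immediate recollision. All other recollisions are in $X_K$.

\begin{lemma}\label{lem:X}
For $u\in\cK_n$ we have
$\tn{X_Ku}\le Cn\,\vep^{5/4}\sup_x\|K(x,\cdot)\|_4\,\tn{D^{1/3}u}$.
\end{lemma}

\begin{proof}
By definition,
\[
(X_Ku)(x)=-\E[\zc_0K(x,x)\zc_0](Qu)(x)
+\sum_{y\ne x}\E_x\bigl[\zc_xK(x,y)\zc_y\E_yu(y)\bigr].
\]
A component $u_S$ contributes only if $x\in S$. In the first term it stays in the
component $S$. In the second it needs $y\notin S$, and it moves to
$(S\setminus\{x\})\cup\{y\}$. Thus each component of $(X_Ku)(x)$ is a sum of at
most $n$ terms. Each term has $L^2(\PP)$ norm at most
$C\vep|K(x,y)|(\E|u_S(y)|^2)^{1/2}$, and each triple $(S,x,y)$ occurs at most
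once. By the Schwarz inequality,
\[
\tn{X_Ku}^2\le Cn\vep^2\sum_S\sum_{x\in S}\E\sum_y|K(x,y)|^2|u_S(y)|^2
\le Cn^2\vep^2\sup_x\|K(x,\cdot)\|_4^2\sum_S\E\|u_S\|_4^2 .
\]
Now apply Lemma~\ref{lem:free}(c).
\end{proof}

\subsection{An a priori bound}

The next lemma gains a square root over $\|G\|\le2/\beta$ for sources in the
range of $Q$. It does not use (R2) or (R3), and it holds for any $\beta$.

\begin{lemma}\label{lem:apriori}
Let $|z|\le C$, $\im z=\beta>0$, and
$\int|R(k;\re z+i\ell)|^2dk\le C/\ell$ for all $\ell\ge\beta$. Put
$\mu=1+\vep/\beta$ and $L=\mu\,(1+\sup_x|R(z)(x,0)|)$. Then for $u\in\cK_n$
\[
\tn{G(z)Qu}\le C(n+1)^2L^2\beta^{-1/2}\tn u .
\]
\end{lemma}

\begin{proof}
Write $\bar R=R(\bar z)$. We first show the trace inequality
\begin{equation}\label{eq:trace}
\tn{Q\bar Ru}^2\le Cn\,\tn{\bar Ru}\,\tn u,\qquad u\in\cK_n .
\end{equation}
Let $\ell=\tn u/\tn{\bar Ru}\ge\beta$. Then
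$\bar Ru=R(\re z-i\ell)\bigl(u+i(\ell-\beta)\bar Ru\bigr)$. By \eqref{eq:Q},
$\tn{Q\bar Ru}\le C\sqrt{n/\ell}\,\tn u$, which is \eqref{eq:trace}.

We argue by duality. Let $\tn\phi=1$ and $w=G(\bar z)\phi$, so that
$\tn w\le2/\beta$. Let $w_n,\phi_n$ be the components in $\cK_n$, and put
$q_n=\sqrt\beta\,\tn{Qw_n}$. We have $q_0=0$, and we must show
$q_n\le C(n+1)^2L^2$. For $n\ge1$ the equation for $w$ reads
$w_n=\bar Rr_n+\bar Rs_n$, with
\[
r_n=\phi_n+\bar z\bar\zeta w_n+\bar z\,aQw_{n+1},\qquad
s_n=\bar z(a^*w_{n-1}+\Lambda w_n)=Qs_n .
\]
Here $\tn{r_n}\le C\mu(1+q_{n+1})$ and $\tn{s_n}\le C\sqrt\vep/\beta$. By
\eqref{eq:Q},
\[
\tn{\bar Rr_n}\le\tn{w_n}+\tn{\bar RQs_n}\le C\sqrt{n\mu}/\beta .
\]
Estimate $Q\bar Rr_n$ by \eqref{eq:trace} and $Q\bar RQs_n$ by \eqref{eq:Q}. This
gives
\[
q_n\le CLn\,(1+q_{n+1})^{1/2}.
\]
The number $B=\sup_n(1+q_n)/(n+1)^2$ is finite, because $q_n\le2/\sqrt\beta$. The
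last inequality implies $B\le1+CL\sqrt B$. Hence $B\le CL^2$.
\end{proof}

For our parameters the hypothesis follows from (R1), and $L\preceq1$ by
\eqref{eq:D}.

\subsection{The non-repeating series}

Let $N=\lceil T^2\rceil$. For any deterministic $\varphi\in\cH$ put
\[
v_0=M\varphi,\qquad v_{n+1}=zMa^*v_n\in\cK_{n+1},\qquad v=\sum_{n=0}^Nv_n,\qquad
\cN=\vep^{-1}\|D^{-2/3}\varphi\|.
\]
By Lemma~\ref{lem:free}(a) and its proof,
$\|M\varphi\|\preceq\|R\varphi\|\preceq\cN$.

\begin{lemma}\label{lem:born}
For $n\le N$,
\begin{equation}\label{eq:vn}
\tn{v_n}\preceq e^{-c'n/T}\|R\varphi\|,\qquad\tn{D^{1/3}v_n}\preceq\cN,\qquad
\tn{Qv_n}\preceq\sqrt\vep\,\|R\varphi\|,
\end{equation}
with $c'>0$ independent of $\vep$. Moreover $\tn{G(z)\varphi-v}\ll\|R\varphi\|$.
\end{lemma}

\begin{proof}
By \eqref{eq:D}, $\|D^{1/3}M\|_{L^2}\preceq\vep^{-1/2}$ and
$\sup_x|M(x,0)|\preceq1$. So \eqref{eq:Q} gives
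\begin{equation}\label{eq:step}
\tn{D^{1/3}v_n}\preceq\tn{v_{n-1}},\qquad
\tn{Qv_n}\preceq\sqrt\vep\,\tn{v_{n-1}},\qquad1\le n\le N.
\end{equation}
Set $v_{-1}=0$. Lemma~\ref{lem:X} and Lemma~\ref{lem:free}(b) then yield
\begin{equation}\label{eq:Xv}
\tn{X_Mv_n}+\tn{X_{\im M}v_n}\ll\vep\,\tn{v_{n-1}},\qquad0\le n\le N.
\end{equation}

Let $E_n=\E\ip{v_n,(T^{-1}+\im\Sigma)v_n}$, so that
$\tn{v_n}^2/T\le E_n\le C\tn{v_n}^2$. By Lemma~\ref{lem:free}(a),
\[
E_{n+1}=|z|^2\vep^{-1}\,\E\ip{v_n,a(\im M)a^*v_n}.
\]
Insert \eqref{eq:X}. By \eqref{eq:mom}, \eqref{eq:Sigma} and
Lemma~\ref{lem:free}(d), the immediate recollision gives the matrix $\im\Sigma$,
up to an error $\ll1$. As $\Sigma$ is bounded,
$\im\Sigma\le(1-c_1/T)(T^{-1}+\im\Sigma)$ for some $c_1>0$. With \eqref{eq:Xv} we
obtain
\[
E_{n+1}\le(1-c_1/T)E_n+\epsilon_1(E_n+E_{n-1}),\qquad\epsilon_1\ll1 .
\]
We may assume $\epsilon_1\le c_1/(8T)$. Induction then gives
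$E_n\le(1-c_1/(2T))^nE_0$. Together with \eqref{eq:step}, $Qv_0=0$, and
Lemma~\ref{lem:free}(a), this proves \eqref{eq:vn}.

Next, $G^{-1}=M^{-1}+\vep\Sigma-z\bar\zeta-z(a+a^*+\Lambda)$ and $av_0=0$.
Therefore
\[
G^{-1}v-\varphi=(\vep\Sigma-z\bar\zeta-za^*)v_N
+\sum_{n<N}(Y_1-z^2X_M)v_n-z\Lambda v,
\]
where $Y_1=\vep\Sigma-z\bar\zeta-z^2\E[\zc_0M(0,0)\zc_0]$. By \eqref{eq:mom},
\eqref{eq:Sigma} and Lemma~\ref{lem:free}(d), $|Y_1|\ll\vep$.

Apply $G$ to this identity. For the first two terms use $\|G\|\le2T/\vep$,
\eqref{eq:Xv}, and the fact that $e^{-c'N/T}$ is smaller than any power of
$\vep$. For the last term, Lemma~\ref{lem:apriori} gives
$\tn{G\Lambda v_n}\preceq\tn{Qv_n}\preceq\sqrt\vep\,\|R\varphi\|$.
\end{proof}

\subsection{Self-averaging}

The operators $a$ and $a^*$ are adjoint in $\cK$. They are nearly adjoint in
$\cH$ as well, when the waves are spread out.

\begin{lemma}\label{lem:adj}
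Let $w,u\in\bigoplus_{n\le N}\cK_n$ and $w_1=(1-Q)w$. Then
\[
\E\bigl|\ip{a^*w,u}-\ip{w_1,au}\bigr|
\le CN(\E\|w_1\|_4^2)^{1/2}\bigl(\sqrt\vep\,(\E\|u\|_4^2)^{1/2}+\tn{au}\bigr).
\]
\end{lemma}

\begin{proof}
Let $Y_x=w_1(x)\cdot\zc_xu(x)$. As $w_1(x)$ does not depend on $\xi_x$, we have
$\E_xY_x=w_1(x)\cdot(au)(x)$. The difference to be estimated is
$\sum_x(Y_x-\E_xY_x)$, and its terms have degree at most $2N+1$. By H\"older's
inequality,
\[
\Bigl(\sum_x|Y_x-\E_xY_x|^2\Bigr)^{1/2}
\le\|w_1\|_4\bigl(C\sqrt\vep\,\|u\|_4+\|au\|\bigr).
\]
The claim follows from Lemma~\ref{lem:sq} and the Schwarz inequality.
\end{proof}

From now on, unprimed quantities refer to $z=\lambda+i\beta$ and primed ones to
$z'=z+\vep\theta$. The following is the ladder equation. It holds for typical
masses, not only in the mean.

\begin{lemma}\label{lem:BS}
Let $\Phi$ be a $2\nu\times2\nu$ matrix function with $\|\Phi\|_\infty\preceq1$,
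and define the constant matrix
$Y_\Phi=\lambda^2\cS\bigl[\vep\int M(k^-)^*\Phi(k)M'(k^+)\,dk\bigr]$. Then
\[
\E\bigl|\ip{v,A_\Phi v'}-\ip{M\varphi,A_\Phi M'\varphi}-\ip{v,A_{Y_\Phi}v'}\bigr|
\ll\cN^2 .
\]
\end{lemma}

\begin{proof}
Let $w=v-v_N$, so that $v=M\varphi+zMa^*w$, and define $w'$ likewise. With
$u=M^*A_\Phi v'$ and $u_0=M'^*A_\Phi^*M\varphi$,
\begin{equation}\label{eq:split}
\ip{v,A_\Phi v'}=\ip{M\varphi,A_\Phi M'\varphi}+z'\ip{u_0,a^*w'}
+\bar z\ip{a^*w,u}.
\end{equation}
By \eqref{eq:vn} and Lemma~\ref{lem:free}(b),(c),
\[
(\E\|w_1\|_4^2)^{1/2}+(\E\|w_1'\|_4^2)^{1/2}\preceq\vep^{1/4}\cN,\qquad
(\E\|u\|_4^2)^{1/2}+\|u_0\|_4\ll\vep^{-3/4}\cN .
\]
We have $au_0=0$ and $au=z'aKa^*w'$, where $K=M^*A_\Phi M'$. The rows of $K$ obey
\[
\|K(x,\cdot)\|_4\le C\|M'^*\|_{\ell^2\to\ell^4}\|\Phi\|_\infty\|M(\cdot,x)\|_2
\ll\vep^{-5/4}.
\]
So $\tn{X_Kw'}\ll\cN$ by Lemma~\ref{lem:X}. The diagonal of $K$ is
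\[
K(x,x)=e^{-2\pi i\vep p\cdot x}\int M(k^-)^*\Phi(k)M'(k^+)\,dk,
\]
and $|K(x,x)|\preceq\vep^{-1}$. For a constant matrix $Y$, the operator $A_Y$ is
multiplication by $e^{-2\pi i\vep p\cdot x}Y$. Hence \eqref{eq:X} and
\eqref{eq:mom} give $\tn{\bar z\,au-A_{Y_\Phi}v'}\ll\cN$. In particular
$\tn{au}\preceq\cN$.

By Lemma~\ref{lem:adj}, the last two terms of \eqref{eq:split} may now be replaced
by $0$ and by $\bar z\ip{w_1,au}$, with errors $\ll\cN^2$ in $L^1(\PP)$. Finally,
$\tn{w_1-v}\ll\cN$ by \eqref{eq:vn}.
\end{proof}

\section{The main term}\label{sec:mainterm}

\subsection{Shell integrals}\label{sec:shell}

Fix a frequency $\lambda$. For a $2\nu\times2\nu$ matrix $Y$ and an observable $f$
on the shells $\{\omega_j=\lambda\}$, put
\[
(\iota Y)_j=\Pi_jY_{++}\Pi_j,\qquad
\Gamma f=2\pi\lambda^2\cS\Bigl[\sum_l\int f_l\,d\rho_{l,\lambda}\Bigr].
\]
Then $L_p=L_p^0+\iota\Gamma$, where $L^0_p$ consists of the first two terms in
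\eqref{eq:L}. Let $\cJ=(s-L^0_p)^{-1}$. Explicitly,
\begin{equation}\label{eq:J}
(\cJ f)_j=\int_0^\infty dt\,e^{-st-itp\cdot\nabla\omega_j}\,
e^{-it\Theta_j^*}f_j\,e^{it\Theta_j}.
\end{equation}

\begin{lemma}\label{lem:shell}
Let $Y=Y(\lambda)$ be H\"older continuous with norm $\preceq1$, with an exponent
depending only on $\gamma$. Put $\Xi(k,\lambda)=\vep M(k^-)^*(f(k)+Y)M'(k^+)$.
Then
\begin{align}
\Bigl|\int\Xi\,dk-2\pi\sum_j\int\bigl(\cJ(f+\iota Y)\bigr)_j\,d\rho_{j,\lambda}
\Bigr|&\ll1,\label{eq:sh1}\\
\Bigl|\int\chi_1(\lambda)\,\Xi\,d\lambda
-2\pi\sum_j\chi_1(\omega_j)\bigl(\cJ(f+\iota Y(\omega_j))\bigr)_j(k)\Bigr|&\ll1,
\label{eq:sh2}
\end{align}
where the second estimate is uniform on $\{\Delta(k)\ge\delta_0/2\}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:shell} and of Lemma~\ref{lem:free}(d)]
Let $\delta=\vep^{c_0}$, with $c_0>0$ small in terms of $\gamma$. Since $\Omega$ is
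Lipschitz, $|\Xi|\preceq\vep^{-1}D(k)^{-2}$. By (R1), the region where
$D>1+1/\delta$ or $\Delta<\delta$ contributes $\ll1$ to $\int\Xi\,dk$. The
remaining region is the disjoint union over $j$ of the sets
\[
\Delta(k)\ge\delta,\qquad\omega_j(k)=\lambda+\vep u,\qquad|u|\le1/\delta .
\]
On such a set the other eigenvalues of $H_0(k)$ are at distance at least $c\delta$
from $\lambda$. The derivatives of $\omega_j$ and $\Pi_j$ are $O(\delta^{-C})$.
Put
\[
r'=(u+\tfrac12p\cdot\nabla\omega_j-\theta-i/T)^{-1},\qquad
m'=(1/r'-\Theta_j)^{-1}\Pi_j,
\]
with $\Theta$ evaluated at $\lambda$. Then
$|\vep R'(k^+)-r'\Pi_j|\preceq\vep\delta^{-C}$. We have
$m'=r'\Pi_j(1+\Sigma m')$ and $\vep M'=\vep R'(1+\Sigma\,\vep M')$. Subtracting
these equations gives
\[
\vep M'-m'=(1+\vep M'\Sigma)(\vep R'-r'\Pi_j)(1+\Sigma m'),
\]
so $|\vep M'(k^+)-m'|\preceq\vep\delta^{-C}$. In the same way $\vep M(k^-)$ is
close to the matrix $m$ obtained from $m'$ by replacing $(p,\theta)$ with
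$(-p,0)$.

Write $dk=\vep\,du\,\rho_{j,\lambda+\vep u}(dk)$. For fixed $u$, the function
$m^*(f+Y)m'$ of $k$ has size $\preceq1$ and gradient $\preceq\Delta^{-C}$, once it
is cut off smoothly to frequencies near $\supp\chi_1$. We drop the restriction
$\Delta\ge\delta$ by (R1), and replace $\rho_{j,\lambda+\vep u}$ by
$\rho_{j,\lambda}$ by Lemma~\ref{lem:coll}(a). Then we extend the $u$-integral to
$\R$. All errors are $\ll1$ if $c_0$ is small.

Use $(u-w)^{-1}=i\int_0^\infty e^{-it(u-w)}dt$, valid for $\im w>0$, for both $m$
and $m'$. Plancherel's theorem and \eqref{eq:J} give
\[
\int_\R du\;m^*(f+Y)m'=2\pi\bigl(\cJ(f+\iota Y)\bigr)_j .
\]
This proves \eqref{eq:sh1}. For \eqref{eq:sh2}, fix $k$ and substitute
$\lambda=\omega_j(k)-\vep u$ instead. The tails are bounded as before. By H\"older
continuity, $\chi_1$, $\Theta$ and $Y$ may be evaluated at $\omega_j(k)$.

Finally, $M'(x,x)-R'(x,x)=\vep\int R'\Sigma M'\,dk$. The same steps, with $p=0$,
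reduce this to $\sum_j\int d\rho_{j,\lambda}\int_\R du\,r'\Theta_jm'$. The
$u$-integral vanishes, since its integrand is $O(u^{-2})$ and analytic in the
lower half-plane. Also $|R'(x,x)-R_0|\ll1$ by Lemma~\ref{lem:coll}(b). This proves
Lemma~\ref{lem:free}(d).
\end{proof}

\subsection{Proof of Proposition \ref{pr:lap}}

By \eqref{eq:lap} and Plancherel's theorem,
\begin{equation}\label{eq:planch}
\int_0^\infty e^{-st}F_t\,dt
=\frac\vep{2\pi}\int d\lambda\,\ip{G\varphi,A_fG'\varphi}.
\end{equation}
Here $G\varphi=(H-z)^{-1}(1+\zeta)^{-1}\varphi$, and
$(1+\zeta)^{-1}\varphi=\chi_0(H)\psi(0)+O(\sqrt\vep)$ by \eqref{eq:fc}. The
spectral theorem for $H$ gives
\[
\vep\int(1-\chi_1)\|G\varphi\|^2d\lambda\le CT\vep,\qquad
\vep\int\|G'\varphi\|^2d\lambda\le CT .
\]
So we may insert $\chi_1(\lambda)$ in \eqref{eq:planch}. Since
$\int D^{-4/3}d\lambda\le C\vep$, we have $\vep\int\cN^2d\lambda\le C$. Errors
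$\ll\cN^2$ in the integrand are therefore admissible. By Lemma~\ref{lem:born} we
may replace $G\varphi$ and $G'\varphi$ by $v$ and $v'$.

Let $Y(\lambda)=\Gamma\tilde f$. Then
\[
\tilde f=\cJ(f+\iota Y),\qquad(1-\Gamma\cJ\iota)Y=\Gamma\cJ f .
\]
The second equation is finite-dimensional. Its coefficients are H\"older
continuous in $\lambda$ with norm $\preceq1$, by Lemma~\ref{lem:coll}(a),(b). The
inverse $(1-\Gamma\cJ\iota)^{-1}=1+\Gamma(s-L_p)^{-1}\iota$ has norm $\preceq1$, by
Lemma~\ref{lem:coll}(c). Thus $Y$ satisfies the hypothesis of
Lemma~\ref{lem:shell}.

Apply Lemma~\ref{lem:BS} with $\Phi=f+Y$. By \eqref{eq:sh1},
$|Y_\Phi-\Gamma\tilde f|\ll1$, that is, $|Y_\Phi-Y|\ll1$. The two terms
$\ip{v,A_Yv'}$ cancel, and we are left with
\[
\E\bigl|\ip{v,A_fv'}-\ip{M\varphi,A_{f+Y}M'\varphi}\bigr|\ll\cN^2 .
\]
Integrate this against $\vep\chi_1(\lambda)\,d\lambda/(2\pi)$. We have
$\Delta(k)\ge\delta_0/2$ on the support of $\hat\varphi(k^\pm)$, and $\chi_1=1$ at
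the frequencies where $\tilde f\ne0$. So \eqref{eq:sh2} turns the second term into
$\ip{\varphi,A_{\tilde f}\varphi}$, up to an error $\ll1$. \qed

\subsection{Proof of Proposition \ref{pr:equi}}

Let $U_h=e^{-ihH_0/\vep}$. As $f(k)$ commutes with $H_0(k)$ and $H_0$ is Lipschitz,
$\|U_h^*A_fU_h-A_f\|\le Ch|p|$. It is therefore enough to show
\begin{equation}\label{eq:equi}
\tn{\psi_{t+h}-U_h\psi_t}\preceq\sqrt h+\vep^c .
\end{equation}
For $t\le\vep^{3/4}$, Duhamel's formula gives $\psi_t=U_t\varphi+O(\vep^{1/4})$. So
we may assume $t\ge\vep^{3/4}$.

Let $\check\chi_1(\tau)=(2\pi)^{-1}\int\chi_1(\lambda)e^{-i\lambda\tau}d\lambda$.
By \eqref{eq:lap} and \eqref{eq:fc}, for $\vep^{3/4}\le t\le T+1$,
\[
\frac1{2\pi i}\int d\lambda\,\chi_1\,e^{-izt/\vep}G\varphi
=\int_{-\infty}^{t/\vep}d\tau\,\check\chi_1(\tau)e^{\beta\tau}e^{i\tau H}\psi_t
=\psi_t+O(\vep^{1/4}).
\]
The same formula holds with $R$ and $U_t\varphi$ in place of $G$ and $\psi_t$. Put
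$b_h=e^{-izh/\vep}-U_h$ and $B_\lambda=b_h(G-R)R^{-1}$. Then
\begin{equation}\label{eq:rep}
\psi_{t+h}-U_h\psi_t
=\frac1{2\pi i}\int d\lambda\,\chi_1\,e^{-izt/\vep}B_\lambda R\varphi
+O(\vep^{1/4}).
\end{equation}

We bound $B_\lambda$ as a map from $\cH$ to $\cK$, by applying
Lemma~\ref{lem:born} to an arbitrary deterministic vector $\phi$. We have
$|b_hR(k)|\le C\min(h/\vep,|R(k)|)$, so $\|b_hR\|_{L^2}^2\le Ch/\vep$. Together
with $M=R+\vep R\Sigma M$ and \eqref{eq:Q}, this gives
\[
\|b_h(v_0-R\phi)\|\preceq h\|R\phi\|,\qquad
\tn{b_hv_{n+1}}\preceq\sqrt h\,\tn{v_n}.
\]
Also $\tn{b_h(G\phi-v)}\ll\|R\phi\|$. Hence
$B:=\sup_\lambda\|B_\lambda\|_{\cH\to\cK}\preceq\sqrt h+\vep^c$.

The disorder is stationary, so $\E[B_\lambda^*B_{\lambda'}]$ commutes with lattice
translations. It is thus a Fourier multiplier, with symbol bounded by $B^2$. The
squared $\cK$ norm of the integral in \eqref{eq:rep} is then at most
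\[
CB^2\int dk\,|\hat\varphi(k)|^2\Bigl(\int d\lambda\,\chi_1|R(k)|\Bigr)^2
\le CB^2|\ln\beta|^2 .
\]
This proves \eqref{eq:equi}. \qed

\section{Dispersion relation}\label{sec:disp}

\subsection{Criteria for regularity}\label{sec:crit}

First assume the conditions (DR1)--(DR4) of \cite{LS}. The measures
$\rho_\lambda$ are constructed in Appendix~A of that paper, and
\[
\int f\,d\rho_\lambda=\frac1{2\pi}\int dt\,e^{it\lambda}\int dk\,f\,e^{-it\omega}.
\]
By (DR3), the inner integral is at most $C(1+|t|)^{-3/2}\|f\|_{C^{d_1}}$. This
gives (R1), and H\"older continuity in $\lambda$ with exponent $1/2$ and constant
$C\|f\|_{C^{d_1}}$. Mollifying $f$ gives (R2). By Plancherel's theorem, the sum in
(R3) is at most
\[
\int\frac{dk}{|\omega(k)-z|}\;\sup_u\int\frac{dk_1\,dk_2}
{|\omega(k_1)-z|\,|\omega(k_2)-z|\,|\omega(k_1-k_2+u)-z|},
\qquad z=\lambda+i\beta .
\]
The first factor is $O(1+|\ln\beta|)$, and (DR4) bounds the second by
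$\beta^{\gamma'-1}$ times logarithms, for some $\gamma'>0$. So $\cR=(0,\infty)$
for small $\gamma$.

In general we use a geometric criterion. It says that the group velocity does not
concentrate in any direction.

\begin{lemma}\label{lem:N}
Let $I$ be a bounded open interval, bounded away from $0$, that contains no
critical value of any $\omega_j|_\cO$. Let $\rho_{j,\lambda}$ be the surface
measure on the shell divided by $|\nabla\omega_j|$. Suppose that for all $j$,
$\lambda\in I$, $\delta>0$ and unit vectors $e$,
\begin{equation}\label{eq:N}
\rho_{j,\lambda}\{\Delta\,|e\wedge\nabla\omega_j|\le\delta\}\le C\delta^{\gamma'}.
\end{equation}
Then $I\subset\cR$, with $\gamma$ depending only on $\gamma'$ and $d$.
\end{lemma}

\begin{proof}
We omit the index $j$. As $\Delta$ and $\nabla\omega$ are bounded, \eqref{eq:N}
bounds the total mass and gives (R1). Let $\chi_\delta$ be a smooth function of
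$\Delta^2|e\wedge\nabla\omega|^2/\delta^2$ that vanishes below $1$ and equals $1$
above $4$. Inserting it changes $\int f\,d\rho_\lambda$ by
$O(\delta^{\gamma'}\|f\|_\infty)$. On its support, $\Delta$ and
$|e\wedge\nabla\omega|$ are at least $c\delta$. Now
\[
\frac d{d\lambda}\int\chi_\delta f\,d\rho_\lambda
=\int\operatorname{div}\Bigl(\chi_\delta f\frac{\nabla\omega}{|\nabla\omega|^2}
\Bigr)d\rho_\lambda=O(\delta^{-C}\|f\|_{C^1}),
\]
and optimizing in $\delta$ gives (R2).

For $x=|x|e$, let $V$ be the component of $e$ tangent to the shells. Then
$e\cdot V\ge c\delta^2$ on $\supp\chi_\delta$. The divergence of a tangent field
with compact support in $\cO$ has $\rho_\lambda$-integral zero. Applied to
$e^{2\pi ik\cdot x}\chi_\delta\Pi\,V/(e\cdot V)$, this gives
\[
\Bigl|\int e^{2\pi ik\cdot x}\,\Pi\,d\rho_\lambda\Bigr|
\le C\delta^{\gamma'}+C\delta^{-C}|x|^{-1}.
\]
So the left side is at most $C(1+|x|)^{-c}$.

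Let $\lambda$ lie in a compact subset of $I$. The frequencies outside $I$
contribute to the kernel of $(\Omega-\lambda-i\beta)^{-1}$ a term that is bounded
in $\ell^2$. The contribution of $I$ is at most $C(1+|\ln\beta|)(1+|x|)^{-c}$, and
its squared $\ell^2$ norm is at most $C/\beta$. Splitting at $|x|=\ell$, the sum
in (R3) is at most $C(1+|\ln\beta|)^4(\ell^d+\ell^{-2c}/\beta)$. Take
$\ell=\beta^{-1/(2d)}$.
\end{proof}

\subsection{Analytic couplings (proof of Theorem \ref{th:disp}(a),(b))}

We use globally subanalytic sets and functions. They are closed under first order
definitions, and a subanalytic subset of $\R$ is a finite union of points and
intervals. On a period cell, $\Delta$, $\omega_j$ and $\nabla\omega_j$ are
subanalytic.

Comte, Lion and Rolin \cite[Th\'eor\`eme 1]{CLR} proved the following. For a
subanalytic family of sets $V_t$ of dimension at most $n$, the parameters for
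which $V_t$ has finite $n$-volume form a subanalytic set. On this set the volume
is a polynomial in subanalytic functions of $t$ and their logarithms. Passing to
subgraphs, the same holds for the integral over $V_t$ of a nonnegative
subanalytic weight. We need two consequences for $t\in\R$, which follow from
Puiseux expansions.
\begin{itemize}
\item[(V1)] If such an integral is finite for almost every $t$, then it is finite
and continuous off a finite set. It grows at most like a power near that set.
\item[(V2)] If it tends to $0$ as $t\downarrow0$, then it is $O(t^c)$ for some
$c>0$.
\end{itemize}

Fix a band $\omega=\omega_j$ on $\cO\cap\{\omega>0\}$. Its critical values form a
subanalytic null set, so they are finite in number.

We claim that only finitely many shells are flat. The corresponding $\lambda$ form
a subanalytic set, so otherwise there are uncountably many. For such a $\lambda$,
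the analytic function $\det(\hat\alpha(k)-\lambda^2)$ vanishes on an entire
hyperplane. If the hyperplane is dense in $\T^d$, then $\lambda^2$ is an
eigenvalue of $\hat\alpha(0)$. In all other cases its normal is rational. So
uncountably many noncritical shells have a flat piece with the same normal $e$.

The zero set of a nonzero analytic function has $\sigma$-finite
$(d-1)$-dimensional measure. Therefore $e\wedge\nabla\omega$ vanishes identically
near one of these pieces. The band is then one-dimensional, contrary to the
assumption. This proves the claim.

On a noncritical shell that is not flat, analyticity shows that
$\rho_\lambda\{e\wedge\nabla\omega=0\}=0$ for every $e$. Hence
\[
\vartheta(k,k')=\Delta(k)\Delta(k')\,|\nabla\omega(k)\wedge\nabla\omega(k')|
\]
is positive $\rho_\lambda\otimes\rho_\lambda$-almost everywhere. The mass
$\rho_\lambda(\cO)$ is integrable in $\lambda$, so (V1) applies to it. Let
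$w(\lambda)$ be a high power of the distance to a finite set containing $0$ and
all exceptional points met so far. Then
$\int w\,\rho_\lambda(\cO)^2d\lambda<\infty$, and
\[
\int d\lambda\,w(\lambda)\,(\rho_\lambda\otimes\rho_\lambda)\{\vartheta\le\delta\}
\longrightarrow0\qquad(\delta\downarrow0).
\]
By the coarea formula this is the integral of a subanalytic weight over a
subanalytic subset of $\{\omega(k)=\omega(k')\}$. By (V2) it is $O(\delta^c)$.
So for a rational $c'\in(0,c)$, the integral
$\int\vartheta^{-c'}d(\rho_\lambda\otimes\rho_\lambda)$ is finite for almost every
$\lambda$. By (V1) it is locally bounded off a finite set.

If $k$ and $k'$ both lie in the set in \eqref{eq:N}, then
$\vartheta(k,k')\le C\delta$. Markov's inequality therefore gives \eqref{eq:N}
with $\gamma'=c'/2$, locally uniformly off that finite set. Lemma~\ref{lem:N}
proves (a).

In (b) the shell is a compact analytic hypersurface without flat pieces. So
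$e\wedge\nabla\omega$, restricted to it, vanishes to finite order at every point,
for every $e$. By compactness there are $n\ge1$ and $c>0$ such that, for all $e$
and all $\lambda$ near $\lambda_0$, at each point of the shell some tangential
derivative of order at most $n$ has size at least $c$. The sublevel set estimate
of van der Corput type gives \eqref{eq:N} with $\gamma'=1/n$. \qed

\subsection{Flat shells (proof of Theorem \ref{th:disp}(c))}

As above, the shell contains an entire rational hyperplane. After a change of
basis of $\Z^d$ it is $\{k_1=k_1^0\}$. Write $k=(k_1,k_\perp)$ and
$\upsilon(k_\perp)=\partial_1\omega(k^0_1,k_\perp)$.

In this subsection $\beta=\eta\vep$, where $\eta\ge1$ is fixed and all constants
are independent of $\eta$. Take the real data with
\[
\hat\psi_+(0,k)=\beta^{-1/2}\,\mathbf 1(|k_1-k_1^0|\le\beta u_0)\,\phi(k_\perp),
\qquad\phi(k_\perp)=1+i\cos2\pi k_2 .
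\]
They satisfy \eqref{eq:IC}, and $\mu_0$ is carried by the hyperplane. Let $I$ be a
small compact interval around $\lambda_0$ without critical values. Let
$f=\chi(\omega)\cos2\pi k_2$, where $\chi=1$ near $\lambda_0$ and $\chi$ is
supported in the interior of $I$.

For $z=\lambda+i\beta$ with $\lambda\in I$ we have $\sup_x|R(x,0)|\le C$. To see
this, use a partition of unity such that some $\partial_i\omega$ does not vanish
on each patch that meets the shell. Integrate first over $k_i$. Linearizing
$\omega$ at the root of $\omega=\lambda$ changes the integrand by $O(1)$. What
remains is the Fourier transform of a smooth cutoff times
$(c(k_i-k_i^*)-i\beta)^{-1}$, which is bounded. Thus Lemma~\ref{lem:apriori}
applies with $L\le C$.

Let $\varphi=(\psi_+(0),0)$. As in \eqref{eq:red} and \eqref{eq:planch},
\[
Z:=2\eta\int_0^\infty e^{-2\eta t}F^\vep_t(0,f)\,dt
=\frac\beta\pi\int_Id\lambda\,\ip{G\varphi,fG\varphi}+o(1).
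\]
Put $v_0=R\varphi$ and $v_1=zRa^*v_0$. By \eqref{eq:Q},
$\tn{v_1}\le C\eta^{-1/2}\|v_0\|$. Moreover,
\[
G\varphi-v_0-v_1=zG\bigl(\bar\zeta(v_0+v_1)+av_1+(a^*+\Lambda)v_1\bigr).
\]
The first two terms in the bracket have norm at most $C\vep\|v_0\|$, since
$av_1=z\E[\zc_0R(0,0)\zc_0]v_0$. The third lies in the range of $Q$, so
Lemma~\ref{lem:apriori} applies to it. Hence
$\tn{G\varphi-v_0-v_1}\le C\eta^{-1}\|v_0\|$. As
$\beta\int\|v_0\|^2d\lambda=\pi\|\varphi\|^2$, we obtain, in $L^1(\PP)$,
\begin{gather*}
Z-\E Z=\sum_yc_y(m_y-\E m_y)+O(\eta^{-1})+o(1),\\
c_y=\frac\beta\pi\re\int_Id\lambda\;z\,\overline{(R^*fR\varphi)_+(y)}\,
(R\varphi)_+(y).
\end{gather*}
Comparing second and fourth moments shows that the sum has $L^1$ norm at least
$c\sqrt\vep\,\|c\|_2$.

To bound $\|c\|_2$ from below, substitute $k_1=k_1^0+\beta u$ and
$\lambda=\lambda_0+\beta w$. Then $\beta R(k)$ converges to
$r_w=(u\upsilon(k_\perp)-w-i)^{-1}$, and it is bounded by $C/(1+|w|)$ for
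$|u|\le u_0$. By dominated convergence, $c_{(y_1,0)}=c_*(\beta y_1)+o(1)$
uniformly in $y_1$, where
\[
c_*(x)=\frac{\lambda_0}\pi\re\int dw\;
\overline{I_x\bigl[\cos(2\pi k_2)|r_w|^2\phi\bigr]}\;I_x[r_w\phi],\qquad
I_x[\,\cdot\,]=\int_{-u_0}^{u_0}\!du\,e^{2\pi iux}\!\int\! dk_\perp[\,\cdot\,].
\]
The function $c_*$ is continuous and independent of $\eta$. Plancherel's theorem
in $x$ and the Poisson formula in $w$ give
\[
\int c_*\,dx=\lambda_0\re\int_{-u_0}^{u_0}du\int dk_\perp\,dk'_\perp\,
\frac{\cos(2\pi k_2)\,\overline{\phi(k_\perp)}\,\phi(k'_\perp)}
{u(\upsilon(k'_\perp)-\upsilon(k_\perp))-2i}.
\]
At $u=0$ the inner integral equals $1/4$. So $c_*\ne0$ if $u_0$ is small, and
$\liminf\beta\|c\|_2^2\ge\int c_*^2\,dx>0$. Altogether,
\[
\liminf_{\vep\to0}\E|Z-\E Z|\ge c\eta^{-1/2}-C\eta^{-1},
\]
which is positive for large $\eta$. If $F^\vep_t-\E F^\vep_t$ tended to zero in
probability for almost every $t$, dominated convergence would give
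$\E|Z-\E Z|\to0$. This is a contradiction. \qed

\section{Energy transport}\label{sec:energy}

For real data, $2|\psi_+(y)|^2=\frac12(|(\Omega q)_y|^2+|\dot q_y|^2)$. Up to
$O(\sqrt\vep)$ in $\ell^1$ this is the energy density used in \cite{LS}. Its
Fourier transform on the kinetic scale is $2F^\vep_t(p,1)$. So
Corollary~\ref{cor:kin} describes the energy density of a typical crystal.

\begin{proof}[Proof of Corollary~\ref{cor:kin}]
By uniform approximation we may take $b\in C^1$. Let $\delta>0$. By \eqref{eq:IC}
and the assumptions on $\mu_0$, there are $\chi\in C_c^\infty(\cR;[0,1])$ and
$w\in C_c(\cO;[0,1])$ with
\[
\limsup_{\vep\to0}\bigl(\|(1-\chi(\Omega))\psi^\vep_+\|
+\|(1-w)\psi^\vep_+\|\bigr)\le\delta .
\]
Choose $\chi_+\in C_c^\infty(\R)$, equal to $1$ on the spectrum of $\Omega$, with
$\limsup\|\chi_+(-\Omega)\psi^\vep_-\|\le\delta$. For a pinned crystal, let
$\chi_+$ vanish on $(-\infty,0]$. For real data the norm equals
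$\|\chi_+(-\Omega)\psi^\vep_+\|$. It is small if $\chi_+$ vanishes below a point
close to $0$, because $\mu_0$ gives no mass to the frequency zero.

Applying \eqref{eq:fc} to $\chi_+-\chi$ shows that
$\|(1-\chi(\Omega))\psi_+(\tau)\|\le C\delta+o(1)$, uniformly in $\tau$. So at a
cost $C\delta+o(1)$ we may replace $f$ by $\chi(\Omega)f$, and then $\psi^\vep_+$
by $w\psi^\vep_+$. Theorem~\ref{th:main} now applies. The function
$w^2e^{tL_p}(\chi(\Omega)f)=w^2\chi(\Omega)e^{tL_p}f$ is continuous on $\T^d$, so
\eqref{eq:IC} gives the limit of the deterministic term. Finally let
$\delta\to0$.
\end{proof}

Theorem~\ref{th:main} covers a diverging number of collisions, and so it reaches
the diffusive regime. For $\nu=1$, let $\ip{\cdot}_\lambda$ be the normalized
average with respect to $\rho_\lambda$, and put
\[
\sigma(\lambda)=2\pi\lambda^2\E[\xi_0^2]\,\rho_\lambda(\T^d),\qquad
\mathsf D(\lambda)=\frac{\ip{\nabla\omega\otimes\nabla\omega}_\lambda}
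{4\pi^2\sigma(\lambda)} .
\]

\begin{corollary}\label{cor:heat}
Let $\nu=1$ and $\E\xi_0^2>0$. Let $\alpha$ decay exponentially and not be
supported on a line. Take any real $\psi(0)\in\cH$ independent of $\vep$, and let
$\ell\to\infty$ with $\ell\le\vep^{-\kappa/3}$. Then for all $t>0$, $p\in\R^d$ and
$b\in C(\T^d)$,
\[
F^\vep_{\ell^2t}(p/\ell,b)\longrightarrow\int dk\,|\hat\psi_+(0,k)|^2\,
e^{-4\pi^2t\,p\cdot\mathsf D(\omega(k))p}\,\ip b_{\omega(k)}
\quad\text{in }L^1(\PP).
\]
\end{corollary}

In words, on the scales $\ell^2/\vep$ in time and $\ell/\vep$ in space, the energy
at frequency $\lambda$ obeys the heat equation with diffusion matrix
$\mathsf D(\lambda)$.

\begin{proof}
By Theorem~\ref{th:disp}(a), for almost every $k$ we have $\omega(k)\in\cR$ and
$\sigma(\omega(k))>0$. As in the previous proof we may replace $b$ by
$\chi(\omega)b$ and apply Theorem~\ref{th:main}. Translations are continuous in
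$L^2$, so $F^\vep_0(p/\ell,f)-\int|\hat\psi_+(0)|^2f\,dk\to0$ uniformly for
$\|f\|_\infty\le1$. It remains to find the limit of $e^{\ell^2tL_{p/\ell}}b$ on one
shell with $\sigma>0$.

On that shell $L_pf=-ip\cdot\nabla\omega\,f+\sigma(\ip f_\lambda-f)$. Comparison
with $L_0$ gives $e^{\sqrt\ell L_{p/\ell}}b=\ip b_\lambda+o(1)$. Put
$w=p\cdot\nabla\omega/\sigma$ and $f_\ell=1-iw/\ell-w^2/\ell^2$. Since $\omega$ is
even, $\ip w_\lambda=0$, and
\[
L_{p/\ell}f_\ell=-\ell^{-2}\sigma\ip{w^2}_\lambda\,f_\ell+O(\ell^{-3}).
\]
Here $\sigma\ip{w^2}_\lambda=4\pi^2p\cdot\mathsf Dp$ and $f_\ell=1+O(1/\ell)$. The
semigroup is a contraction, so the claim follows.
\end{proof}

\appendix

\section{The collision operator}\label{app:coll}

On $\cO$ the gaps between the bands are at least $c\Delta$. Hence the derivatives
of $\Pi_j$, and those of $\omega_j$ away from the frequency zero, are bounded by
powers of $1/\Delta$.

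\begin{lemma}\label{lem:coll}
The following hold uniformly on compact subsets of $\cR$.
\begin{itemize}
\item[\rm(a)] If $|f|\le1$ and $|\nabla f|\le\Delta^{-n}$ on $\cO$, then
$\lambda\mapsto\int f\,d\rho_{j,\lambda}$ is H\"older continuous, with bounded
norm and an exponent depending only on $\gamma$ and $n$. For bounded continuous
$f$ it is continuous.
\item[\rm(b)] $\int R(k;z)\,dk$ is H\"older continuous up to the real axis from
above. So $\Theta$ is H\"older continuous, and
$\im\Theta=\pi\lambda^2\E[\xi_0\,\mathsf n\,\xi_0]\ge0$, where
$\mathsf n=\sum_j\int\Pi_j\,d\rho_{j,\lambda}$.
\item[\rm(c)] $e^{tL_p}$ is a contraction on the bounded continuous observables at
each frequency. It preserves continuity on $\cO$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Cut $f$ off smoothly to $\{\Delta\ge\delta\}$. This costs $C\delta^\gamma$ by
(R1). The new function has $C^1$ norm $O(\delta^{-n-1})$. Apply (R2) and optimize
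in $\delta$. The second claim follows by approximation.

(b) By (a), $\mathsf n$ is H\"older continuous. It is the density of the spectral
measure whose Stieltjes transform is $\int(\Omega-z)^{-1}dk$. The
Plemelj--Privalov theorem gives the continuity, and
$\im g=\pi\mathsf n/(2\lambda)$.

(c) By (b), $L_0$ annihilates the observable $f_j=\Pi_j$. Expand $e^{tL_p}$ in
powers of the gain term in \eqref{eq:L}. This writes $(e^{tL_p}f)_j(k)$ as an
integral over collision histories of terms $e^{i\phi}V^*f_l(k')V$. The phase
$\phi$ is real and vanishes for $p=0$, and the matrix $V$ does not depend on $p$.
Since $e^{tL_0}$ preserves the identity, $V^*V$ integrates to $\Pi_j$. The Schwarz
inequality now gives the contraction property. Continuity follows from (a) and
(b).
\end{proof}

\section{A square function bound}\label{app:sq}

A random variable has \emph{degree at most} $n$ if it lies in the $L^1$ closure of
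the span of functions of at most $n$ of the $\xi_x$. The product of elements of
$L^2$ with Hoeffding degrees $n_1$ and $n_2$ has degree at most $n_1+n_2$.

\begin{lemma}\label{lem:sq}
Let $Y_x$ have degree at most $n$, with $n\ge1$, $\E_xY_x=0$ and
$\sum_x\E|Y_x|<\infty$. Then
\[
\E\Bigl|\sum_xY_x\Bigr|\le6n\,\E\Bigl(\sum_x|Y_x|^2\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
For $0<t<1$, keep each $\xi_x$ independently with probability $t$ and resample it
otherwise. Let $b_x$ be the indicator that $\xi_x$ is kept, and let $\xi'$ be the
new configuration. Put $(\mathcal T_tZ)(\xi)=\E[Z(\xi')\,|\,\xi]$. This operator is
symmetric. For $|Z|\le1$,
\[
(1-\E_x)\mathcal T_tZ=(1-t)^{-1}\operatorname{Cov}(Z(\xi'),b_x\,|\,\xi).
\]
The $b_x$ are independent with variance $t(1-t)$. Bessel's inequality therefore
gives the pointwise bound $\sum_x|(1-\E_x)\mathcal T_tZ|^2\le(1-t)^{-1}$. With
$Y=\sum_xY_x$ it follows that
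\[
|\E[Z\,\mathcal T_tY]|=\Bigl|\sum_x\E\bigl[Y_x\,(1-\E_x)\mathcal T_tZ\bigr]\Bigr|
\le(1-t)^{-1/2}\,\E\Bigl(\sum_x|Y_x|^2\Bigr)^{1/2}.
\]
The function $t\mapsto\E[Z\,\mathcal T_tY]$ is a polynomial of degree at most $n$,
with value $\E[ZY]$ at $t=1$. By the extremal property of Chebyshev polynomials,
this value is at most $((1+\sqrt h)/(1-\sqrt h))^n$ times the maximum modulus on
$[0,1-h]$. For $\sqrt h=1/(2n)$ the factor is at most $3$. Now take the supremum
over $Z$.
\end{proof}

\end{document}
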